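# Exact Online Maximum Flow and Bipartite Matching in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In the online parametric maximum flow problem, a directed network undergoes updates that raise capacities at the source or lower capacities at the sink. The task is to know the maximum flow value after every update. We give a deterministic data structure that maintains the *exact* value and a minimum cut in $m^{1+o(1)}$ total time, for polynomially bounded integer capacities. The classical bound for this problem is $\tilde O(mn)$, due to Gallo, Grigoriadis and Tarjan.

Our second result explicitly maintains a *maximum* bipartite matching while the vertices of one side arrive online. It takes $m^{1+o(1)}$ expected time against an adaptive adversary and makes $O(n\log^3 n)$ replacements. This improves on the $O(m\sqrt n)$ time of Bosek et al. [FOCS'14]. With integer edge weights up to $P$, we maintain the exact optimum in $m^{1+o(1)}P$ time, and the linear dependence on $P$ is necessary under the OMv conjecture.

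The key technique is a vertex-by-vertex comparison between the prices of a crudely centered interior point and those of an exact market equilibrium. It lets one potential function pay for every change of the optimum.

## 1 Introduction

Maximum flow in an $m$-edge network can be computed in $m^{1+o(1)}$ time [CKL+22]. It is natural to ask when the same total time suffices for a network that changes over time. For exact answers, edge insertions alone already make this impossible under the online matrix-vector (OMv) conjecture [HKNS15, Dah16]. Work on fast dynamic flow algorithms has therefore concentrated on approximation.

One classical model escapes these lower bounds. Suppose that supply only grows and sink capacity only shrinks. The source side of the minimum cut then only grows, and the distance labels of a push-relabel algorithm stay valid. This makes the model the flow analogue of decremental shortest paths. It includes bipartite matching with clients that arrive one at a time.

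We show that this model can be solved exactly in almost-linear total time.

### 1.1 Previous Work

We write $\tilde O(\cdot)$ to hide polylogarithmic factors.

**Partially Dynamic Shortest Paths.** Even and Shiloach [ES81] maintain exact single-source distances under deletions in $O(mn)$ time. Bernstein, Probst Gutenberg and Saranurak [BPS21] obtained $(1+\epsilon)$-approximate distances in undirected graphs deterministically in $m^{1+o(1)}$ time, and derived approximate min-cost flow from this. Almost-linear bounds for approximate distances are now also known in directed graphs, under insertions [Liu25] and under deletions [CLMW26].

**Dynamic Flow via Interior Point Methods.** The framework of [BLS23], implemented in [CKL+24] and dualized in [BCK+24], detects in $m^{1+o(1)}$ time when the optimum of a partially dynamic flow problem crosses one fixed threshold. This yields $(1+\epsilon)$-approximations in $m^{1+o(1)}/\epsilon$ time.

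**Online Parametric Flow.** Gallo, Grigoriadis and Tarjan [GGT89] showed that push-relabel answers an online sequence of $O(n)$ monotone instances within its static bound of $O(mn\log(n^2/m))$. If the sequence is known in advance, divide and conquer reduces the problem to static maximum flow. That reduction is unavailable when later updates depend on earlier answers.

**Online Matching with Replacements.** Here a maximum matching must be kept while clients arrive with their edges, and $\Omega(n\log n)$ replacements may be needed [GKKV95]. Bosek, Leniowski, Sankowski and Zych [BLSZ14] achieved $O(m\sqrt n)$ total time. Bernstein, Holm and Rotenberg [BHR19] proved that shortest augmenting paths make only $O(n\log^2 n)$ replacements, but their running time does not improve on $m\sqrt n$. To our knowledge, no faster bound was known for sparse graphs, even for maintaining the size of the matching.

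**Limitations of Existing Approaches.** Threshold algorithms restart whenever the threshold moves, and an exact algorithm must move it after nearly every update. Label-based algorithms never restart, but they pay for each unit by which each label rises.

### 1.2 Our Results

Throughout, $n$ bounds the number of vertices, and $m\ge n$ bounds the total number of vertices, edges and updates. Both bounds are given in advance. All input numbers are integers bounded by $m^{O(1)}$.

**Theorem 1.1 (Online Parametric Maximum Flow).** *Consider a directed network undergoing the following updates:*

- *raise the capacity of an edge leaving the source;*
- *lower the capacity of an edge entering the sink;*
- *insert a vertex, together with its outgoing edges and an edge from the source.*

*There is a deterministic data structure that maintains the exact maximum flow value and an explicit minimum cut in $m^{1+o(1)}$ total time.*

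**Theorem 1.2 (Online Matching).** *Consider a bipartite graph whose servers have integer capacities and whose clients arrive one at a time with their edges. There is a Las Vegas algorithm that explicitly maintains a maximum assignment of clients to servers. Its expected total time is $m^{1+o(1)}$, even against an adaptive adversary, and it always makes $O(n\log^3 m)$ replacements in total.*

The time is optimal up to the subpolynomial factor. The number of replacements is optimal up to $O(\log^2 m)$.

**Theorem 1.3 (Weights).** *Suppose that clients arrive with integer supplies and that edges have integer weights in $[1,P]$. There is a deterministic data structure that maintains the exact value of a maximum-weight assignment, and an optimal dual solution, in $m^{1+o(1)}P$ total time. Under the OMv conjecture, total time $m^{1+o(1)}P^{1-\delta}$ is impossible for every constant $\delta>0$.*

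All time bounds are amortized. We do not know how to make Theorem 1.2 deterministic.

### 1.3 Applications

- **Vertex failures.** Deleting a server lowers a sink capacity. Theorem 1.1 therefore maintains the exact maximum matching size under any mix of client arrivals and server deletions.
- **Admission of disjoint paths.** Terminals of a digraph arrive online. Each is accepted if it and all earlier accepted terminals have disjoint paths to a fixed target set. This happens exactly when the flow value increases, so all decisions together take $m^{1+o(1)}$ time.
- **Orientations.** An arriving edge can be viewed as a client adjacent to its two endpoints. Theorem 1.2 then maintains a largest set of edges oriented within given out-degree bounds.

### 1.4 Technical Contributions

**Key Technique: Comparing Prices Vertex by Vertex.** A fast dynamic interior point method is only crudely centered, and its potential may be far from the minimum. We show that its price at *every* vertex is nevertheless at most $O(\log m)$ times the price in an exact equilibrium (Lemma 5.4). The equilibrium is never computed. It is a weighted form of the balanced flows that [BHR19] use to count replacements. Our lemma makes it usable for bounding running time.

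**Rounding by a Random Walk.** Goel, Kapralov and Khanna [GKK13] find augmenting paths in regular graphs by a random walk. We use an entropy argument to show that our fractional solution guides such a walk in every bipartite graph, for every current matching.

## 2 Overview of Techniques

All three theorems reduce to a bipartite problem in which clients arrive with supplies and servers have capacities.

**Keeping a Reserve.** We maintain a fractional flow in which each client $c$ sends its accepted supply $a_c$ plus a *reserve* $z_c>0$. Each server $s$ keeps unused capacity $z_s>0$. A logarithmic barrier pushes the reserves up, and a min-ratio cycle data structure keeps the flow approximately centered. Being centered means that there are prices with $y_v\approx w_v/z_v$, where the weight $w_v$ is roughly the degree.

**Accepting Supply.** To accept supply at $c$, we relabel half of its reserve as supply and center again. We repeat until all of the supply is accepted or the reserve is polynomially small. In the second case, a graph search from $c$ finds an almost saturated set, and integrality turns it into an exact minimum cut.

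**Bounding the Work.** One relabeling raises the barrier potential by $O(w_c)$, and the running time is proportional to the sum of these increases. The difficulty is that centering may undo an increase, so the barrier itself does not bound the sum.

We use a second function $\Lambda$, the optimal value of a barrier on the reserves alone. It only grows, and it never exceeds $\tilde O(m)$. Accepting $\delta$ units at $c$ raises $\Lambda$ by at least $\delta y^*_c$, where $y^*$ denotes the equilibrium prices. Since $\delta\approx w_c/y_c$ and $y_c\le O(\log m)\,y^*_c$, each relabeling raises $\Lambda$ by $\Omega(w_c/\log m)$. The total work is therefore almost linear.

## 3 Preliminaries

**Bipartite Instances.** Each client $c\in C$ has a supply $b_c\ge1$, and each server $s\in S$ has a capacity $u_s\ge1$. Edges are directed from clients to servers, are not parallel, and have unbounded capacity. Servers arrive without edges. Clients arrive with all of their edges, and we may ignore clients that have none.

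We put $V=C\cup S$ and fix an upper bound $U=m^{O(1)}$ on the total server capacity. For a vector $h$ and a set $T$, we write $h(T)=\sum_{v\in T}h_v$. We assume that $m$ exceeds a sufficiently large constant.

**Closed Sets.** A set $Z\subseteq V$ is *closed* if it contains every neighbor of each of its clients. The maximum flow value $F$ equals the minimum, over closed sets $Z$, of
$$\mathrm{cut}(Z)=u(Z\cap S)+b(C\setminus Z).$$
If $Z$ attains this minimum, then every maximum flow fills the servers of $Z$ from the clients of $Z$. It also routes the entire supply of all other clients outside $Z$.

**Min-Ratio Cycles.** The following is our only black box.

**Theorem 3.1 ([CKL+24, Section 3]).** *There are $\alpha=m^{o(1)}$ and a deterministic data structure with the following guarantees. It stores a graph with $O(m)$ arcs and a circulation, which is initially zero. Each arc $j$ has a length $\bar\ell_j\in[m^{-O(1)},m^{O(1)}]$ and a polynomially bounded gradient $g_j$. Given parameters $q,\Gamma\in[m^{-o(1)},1]$, it supports:*

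- *inserting an arc, changing an arc's length and gradient, and reading the flow on an arc;*
- *`ApplyCycle`, which has one of two outcomes:*
  - *It certifies that $g^\top\Delta\ge-\alpha q\sum_j\bar\ell_j|\Delta_j|$ for every circulation $\Delta$.*
  - *It adds a circulation $\Delta$ with $\sum_j\bar\ell_j|\Delta_j|=\Gamma$ and $g^\top\Delta\le-q\Gamma$. It then reports a set of arcs that includes every arc whose flow has moved by more than $\Gamma/\bar\ell_j$ since the arc was last inserted, changed or reported.*

*Any $t\le m^{O(1)}$ operations take $(m+t)m^{o(1)}$ total time, including reporting.*

The solver interface in [CKL+24, Definition 3.7 and Theorem 3.8] changes and reads only reported arcs. The structure beneath it is fully dynamic, and it stores the circulation in dynamic trees with $m^{o(1)}$ copies of each arc. Both operations are thus available on every arc, as stated above. A simpler min-ratio cycle structure appears in [KMPS26]. We use the arithmetic conventions of [CKL+24].

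**Parameters.** We fix
$$H=\lceil\ln(4U)\rceil,\qquad K=24(H+1),\qquad w_0=K\lceil m/n\rceil,\qquad W=5Km,$$
$$\theta=W^{-5},\qquad \rho=\frac{\theta}{24W^2},\qquad B=12(\lceil\log_2W\rceil+2).$$
We use Theorem 3.1 with $q=1/(4\alpha)$ and $\Gamma=q/100$.

## 4 Main Components

### 4.1 The Fractional Flow

We maintain accepted supplies $a_c\in[0,b_c]$, edge flows $x_e>0$ and reserves $z_v>0$. They satisfy
$$\sum_s x_{cs}=a_c+z_c\quad(c\in C),\qquad\qquad \sum_c x_{cs}+z_s=u_s\quad(s\in S).\tag{1}$$
The *slack* of a set $T\subseteq V$ is $f(T)=u(T\cap S)-a(T\cap C)$.Let $x^{\rm in}(T)$ and $x^{\rm out}(T)$ be the flows on the edges entering and leaving $T$. Every solution of (1) satisfies
$$f(T)=z(T)+x^{\rm in}(T)-x^{\rm out}(T).\tag{2}$$
In particular, $f(T)\ge z(T)$ when $T$ is closed.

We add a root $r$ and regard $z_v$ as the flow on an arc $(r,v)$. Adding a circulation then preserves (1). The word *arc* will mean either an edge or a root arc, and $x_j$ denotes the flow on arc $j$. All of these flows are at most $U$.

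**Weights.** Every edge has weight $1$. The root arcs have weights
$$w_s=1+\deg(s),\qquad w_c=K\deg(c)+w_0,$$
where degrees refer to the current graph. The total weight of all arcs never exceeds $W$.

### 4.2 The Potential

Define
$$\Psi=\sum_j w_j\Big(\ln\frac U{x_j}+\frac\rho{x_j}\Big),\qquad\qquad \ell_j(x)=w_j\Big(\frac1x+\frac\rho{x^2}\Big).$$
Every summand of $\Psi$ is nonnegative, and $\partial\Psi/\partial x_j=-\ell_j(x_j)$. The term $\rho/x_j$ only serves to keep flows from becoming superpolynomially small.

Each $x_j$ is represented as an explicit offset plus the flow stored by Theorem 3.1. To *refresh* arc $j$, we read $x_j$, set its length to $\bar\ell_j=\ell_j(x_j)$, and set its gradient to $-\bar\ell_j$. Whenever the algorithm creates an arc, or directly changes its flow or weight, it refreshes that arc.

### 4.3 Algorithm

We also maintain a set $Z$ of *frozen* vertices, which is initially empty. Frozen vertices remain in the fractional flow.

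**Center.** Call `ApplyCycle` and refresh the reported arcs. Repeat until a certificate is returned. We call the resulting state *centered*.

**AddServer$(s)$.** Set $z_s\gets u_s$, and call Center.

**AddClient$(c)$.**

1. Set $a_c\gets0$ and $z_c\gets\rho\deg(c)$.
2. For each neighbor $s$, set $x_{cs}\gets\rho$ and $z_s\gets z_s-\rho$.
3. Call Center, and then call Raise$(c,b_c)$.

**Raise$(c,\beta)$.** While $a_c<\beta$, do the following.

1. If $z_c<\theta$, call Freeze$(c)$ and return.
2. Put $\delta=\min\{z_c/2,\ \beta-a_c\}$, and set $a_c\gets a_c+\delta$ and $z_c\gets z_c-\delta$. We call this a *conversion*. It is *full* if $\delta=z_c/2$.
3. Call Center.

**Freeze$(c)$.** Search from $c$ without entering $Z$. From a client, follow every edge. From a server, follow backwards every edge with $x_e\ge12n\theta$. Add the set $R$ of vertices reached to $Z$.

Section 6 splits the call to Raise into two calls with increasing targets. The analysis below allows this.

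## 5 Analysis

We prove the following statement.

**Theorem 5.1.** *After every arrival, $Z$ is closed, $\mathrm{cut}(Z)=F$, and*
$$F-24W^{-3}\le a(C)\le F.$$
*The total time is $m^{1+o(1)}$.*

Until Lemma 5.5 we assume that $\Psi\le W^2$ has held so far. That lemma justifies the assumption. It implies $x_j\ge\rho/W^2$, so all lengths lie in the range required by Theorem 3.1.

We will repeatedly use the following invariant:
$$f(T)\ge\theta/2\quad\text{for every nonempty closed set }T.\tag{3}$$
To verify it, note that a nonempty closed set contains a server. Hence (3) survives the arrival of a server, and the arrival of a client with $a_c=0$. A conversion at $c$ affects only sets containing $c$. By (2), a closed set containing $c$ afterwards has slack at least $z_c\ge\theta/2$.

### 5.1 Centered States

**Lemma 5.2 (Prices).** *Each circulation applied by Center lowers $\Psi$ by at least $q\Gamma/2$. In every centered state there are prices $y_v$, with $y_r=0$, such that each arc $j=(v,v')$ satisfies*
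$$\frac{w_j}2\le x_j\,(y_{v'}-y_v)\le3w_j.\tag{4}$$
*Moreover, $\max_v y_v\le6W^2/\theta$, every arc has $x_j\ge2\rho$, and $y_v$ is within a factor of $2$ of the stored length of $(r,v)$.*

*Proof.* Let $\bar x_j$ be the flow on arc $j$ at its last refresh. At all times, including while a circulation is being added, $\bar\ell_j|x_j-\bar x_j|\le2\Gamma$. Since $\bar\ell_j\ge1/\bar x_j$, we get $|x_j/\bar x_j-1|\le q/50$. Thus flows stay positive, and
$$\ell_j(x_j)\in(1\pm q/10)\,\bar\ell_j.$$
Integrating the derivative of $\Psi$ along the circulation shows that $\Psi$ changes by at most $-q\Gamma+q\Gamma/10$.

Now suppose that a certificate is returned. Give each arc cost $-\frac34\bar\ell_j$ in the forward direction and $\frac54\bar\ell_j$ in the backward direction. Since $\alpha q=1/4$, no cycle has negative cost. Negating a feasible potential and normalizing $y_r=0$ gives
$$\tfrac34\bar\ell_j\le y_{v'}-y_v\le\tfrac54\bar\ell_j,$$
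and therefore
$$\tfrac12\ell_j(x_j)\le y_{v'}-y_v\le\tfrac32\ell_j(x_j).\tag{5}$$
This implies the lower bound in (4).

It also shows that prices on $V$ are positive and increase along edges. So $\{v:y_v\ge\tau\}$ is closed for every $\tau>0$. By (3), (1) and (5), in that order,
$$\frac\theta2\max_vy_v\le\int_0^\infty f(\{v:y_v\ge\tau\})\,d\tau=\sum_{j=(v,v')}x_j(y_{v'}-y_v)\le\frac32\sum_jw_j\Big(1+\frac\rho{x_j}\Big).$$
The last expression is at most $\frac32(W+\Psi)\le3W^2$. Hence $\max_vy_v\le6W^2/\theta$.

The lower bound in (4) now gives $x_j\ge\theta/(12W^2)=2\rho$. Consequently $\ell_j(x_j)\le2w_j/x_j$, and (5) gives the upper bound in (4). ∎

Every arrival starts from a centered state. Since $z_s\ge2\rho$ there, AddClient keeps all reserves positive.

### 5.2 The Equilibrium

For the current graph, weights and accepted supplies, let
$$\Lambda=\min\Big\{\sum_{v\in V}w_v\ln\frac U{z_v}\ :\ x\ge0,\ z>0,\ (x,z)\text{ satisfies (1)}\Big\}.$$
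This is an Eisenberg–Gale program [EG59]. Fix a minimizer $(x^*,z^*)$ and put $y^*_v=w_v/z^*_v$.

Increasing $x_{cs}$ raises $z_c$ and lowers $z_s$ by the same amount. Optimality therefore gives, for every edge $(c,s)$,
$$y^*_s\ge y^*_c,\qquad\text{with equality if }x^*_{cs}>0.\tag{6}$$

**Lemma 5.3.** *The value $\Lambda$ never decreases, and*
$$0\le\Lambda\le\Lambda_{\max}:=W\ln(2nU/\theta).$$
*Raising $a_c$ by a total of $\delta$, with no arrival in between, raises $\Lambda$ by at least $\delta y^*_c$. Here $y^*$ is taken before the increase.*

*Proof.* All summands are nonnegative. For the upper bound, let $\eta=\theta/(2n)$. By (3) and Hall's condition, the supplies $a_c+\eta$ can be routed into the capacities $u_s-\eta$. This gives a solution with every reserve at least $\eta$.

Next consider an arrival. Take any solution of the new program and remove the new vertex together with its flow. This yields a solution of the old program whose reserves are no smaller, and the old weights are no larger. So arrivals do not decrease $\Lambda$.

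Finally, let $(x',z')$ be feasible after $a_c$ is raised by $\delta$. By (1) and (6),
$$\sum_vy^*_vz'_v\le\sum_su_sy^*_s-\sum_{c'}a_{c'}y^*_{c'}-\delta y^*_c=\sum_vy^*_vz^*_v-\delta y^*_c.$$
By convexity, the objective at $z'$ is at least $\Lambda-\sum_vy^*_v(z'_v-z^*_v)$. This is at least $\Lambda+\delta y^*_c$. ∎

The next lemma is the main step. Its proof uses ball growing in the style of [LR99].

**Lemma 5.4 (Price Comparison).** *In every centered state, $y_v\le By^*_v$ for all $v\in V$.*

*Proof.* Fix $v$ and put $Y=y_v$. Define
$$A=\{v':y^*_{v'}>y^*_v\},\qquad\qquad T_\tau=\{v'\notin A:y_{v'}\ge\tau\}\quad\text{for }\tau\in[Y/2,Y].$$
Each $T_\tau$ contains $v$, and $A$ is closed by (6). We evaluate $f(T_\tau)$ through (2) twice.

*In the equilibrium.* The prices $y$ increase along edges, so an edge leaving $T_\tau$ must end in $A$. By (6), such an edge carries no flow in $x^*$. Every vertex outside $A$ has equilibrium price at most $y^*_v$. Hence
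$$f(T_\tau)\ge z^*(T_\tau)\ge w(T_\tau)/y^*_v.$$

*In the maintained flow.* By (4), we have $z(T_\tau)\le6w(T_\tau)/Y$. Combining the two evaluations gives
$$\frac{w(T_\tau)}{y^*_v}\le\frac{6w(T_\tau)}Y+x^{\rm in}(T_\tau).\tag{7}$$

*Choosing the threshold.* Divide $[Y/2,Y]$ into $h=\lceil\log_2W\rceil+1$ equal intervals. Since $1\le w(T_\tau)\le W$, one of these intervals $[\tau_1,\tau_2]$ satisfies
$$w(T_{\tau_1})\le2w(T_{\tau_2}).$$
Choose $\tau$ uniformly at random in this interval.

Suppose that an edge $(c,s)$ enters $T_\tau$. Then $s\notin A$, and so $c\notin A$ because $A$ is closed. It follows that $y_c<\tau\le y_s$. For a fixed edge, this event has probability at most $2h(y_s-y_c)/Y$. By (4), the edge therefore contributes at most $6h/Y$ to $\mathbb E[x^{\rm in}(T_\tau)]$.

Only edges whose server lies in $T_{\tau_1}$ can contribute. There are at most $w(T_{\tau_1})$ of them, since $w_s\ge\deg(s)$. Taking expectations in (7) gives
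$$\frac{w(T_{\tau_2})}{y^*_v}\le\frac{6(h+1)\,w(T_{\tau_1})}Y\le\frac{12(h+1)\,w(T_{\tau_2})}Y.$$
Since $B=12(h+1)$, the lemma follows. ∎

### 5.3 Total Update Time

**Lemma 5.5.** *All increases of $\Psi$ sum to $O(W\log^2m)$. In particular, $\Psi\le W^2$ at all times.*

*Proof.* Only arrivals and conversions increase $\Psi$, and each starts from a centered state.

*Arrivals.* Each new unit of weight sits on an arc with flow at least $\rho$. It adds at most $\ln(U/\rho)+1=O(\log m)$ to $\Psi$.

Each new edge also lowers one reserve $z_s\ge2\rho$ by $\rho$. By (5) and Lemma 5.2, this adds at most
$$\rho\,\ell_s(z_s/2)\le4\rho\,\ell_s(z_s)\le8\rho y_s\le2.$$
So arrivals contribute $O(W\log m)$ in total.

*Conversions.* A conversion at $c$ at most halves $z_c\ge\theta$, so it adds at most $2w_c$ to $\Psi$. Each client has at most two conversions that are not full. These contribute $O(W)$ in total.

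By Lemma 5.3, Lemma 5.4 and (4), a full conversion raises $\Lambda$ by at least
$$\frac{z_c}2\,y^*_c\ge\frac{z_cy_c}{2B}\ge\frac{w_c}{4B}.$$
So full conversions contribute at most $8B\Lambda_{\max}=O(W\log^2m)$.

The bound on each increase used $\Psi\le W^2$ only at earlier times. The sum of the increases is less than $W^2$, so the assumption holds throughout by induction. ∎

Since $\Psi\ge0$, Lemmas 5.2 and 5.5 bound the number of applied circulations by
$$O\big(W\log^2m/(q\Gamma)\big)=m^{1+o(1)}.$$
The proof of Lemma 5.5 also bounds the number of conversions by $\tilde O(m)$. Each vertex is frozen at most once, so all searches together read $O(m)$ flow values. Theorem 3.1 now gives the running time in Theorem 5.1.

### 5.4 Correctness

The set $Z$ is closed, because Freeze follows all edges of the clients it reaches and old clients never gain edges.

Consider a call Freeze$(c)$ that reaches the set $R$. Since $z_c<\theta$, inequality (4) gives $y_c>1/(2\theta)$. A forward step of the search increases the price. A backward step uses an edge with flow at least $12n\theta$, so it lowers the price by at most $1/(4n\theta)$. Every $v\in R$ thus has $y_v\ge1/(4\theta)$, and hence $z_v\le12\theta w_v$.

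An edge entering $R$ cannot start in the old set $Z$, which is closed. Its flow is therefore less than $12n\theta$, since otherwise the search would have followed it. By (2),
$$f(R)\le12\theta\,w(R)+12n\theta\,w(R)\le24n\theta\,w(R).$$
The sets $R$ are disjoint, and their slacks never change afterwards. Summing over them gives
$$f(Z)\le24n\theta W\le24W^{-3}.\tag{8}$$

Once an arrival has been processed, every client outside $Z$ has $a_c=b_c$. Hence $\mathrm{cut}(Z)=a(C)+f(Z)$. Removing the client reserves from $x$ leaves a feasible flow of value $a(C)$. Therefore
$$a(C)\le F\le\mathrm{cut}(Z)\le a(C)+24W^{-3}.$$
Both $F$ and $\mathrm{cut}(Z)$ are integers, so they are equal. This completes the proof of Theorem 5.1. ∎

## 6 Implementing Augmenting Paths

We now prove Theorem 1.2. All supplies are $1$, and $M$ denotes the current maximum assignment.

### 6.1 Algorithm

When a client $c_0$ arrives, we first raise it only to $1/4$. If it is frozen during this call, we leave $M$ unchanged. Otherwise, we pause in the centered state with $a_{c_0}=1/4$ and augment $M$ as described below. We then call Raise$(c_0,1)$.

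This rule augments at the right times. By Theorem 5.1, the old clients have total accepted supply between $F_{\rm old}-1/10$ and $F_{\rm old}$. If $a_{c_0}$ reaches $1/4$, then $a(C)>F_{\rm old}$, so $F$ increases. Conversely, if $F$ increases, then $a_{c_0}$ ends at $9/10$ or more.

**The Walk.** Put $o_c=a_c+z_c$. Starting at $c_0$, repeat the following steps.

1. At client $c$, choose a server $s$ with probability $x_{cs}/o_c$.
2. If $s$ is not full in $M$, the walk succeeds.
3. Otherwise, move to a uniformly random client that $M$ assigns to $s$.

Let $\bar\ell$ be the stored length of the arc $(r,c_0)$. We restart the walk if it has not succeeded within
$$L=\big\lceil4\big(1+H(1+12\bar\ell/w_0)\big)\big\rceil$$
client visits. When it succeeds, we erase its loops and augment $M$ along the remaining alternating path.

**Sampling a Step.** For each client, we keep the last refreshed values $\bar x_{cs}$ in a balanced tree. We sample an edge proportionally to $\bar x_{cs}$, read the exact $x_{cs}$, and accept with probability $x_{cs}/(2\bar x_{cs})$. This gives the exact distribution in $O(1)$ expected trials.

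### 6.2 Analysis

Let $Y=y_{c_0}$ during the pause. Afterwards $a_{c_0}$ grows by more than $1/2$, which by Lemmas 5.3 and 5.4 raises $\Lambda$ by at least $Y/(2B)$. Summing over all clients for which we augment gives
$$\sum Y\le2B\Lambda_{\max}.\tag{9}$$

**Lemma 6.1.** *For every maximum assignment $M$ of the old clients, one attempt succeeds with probability at least $1/2$.*

*Proof.* For the analysis, remove the limit $L$. Instead, stop the walk when it chooses a server that is not full or has price greater than $3Y$. Call these the *stopping* servers.

*The walk avoids frozen clients.* A frozen server has $z_s\le f(Z)\le24W^{-3}$ by (8), so its price is at least $W^3/48$. By (9), this exceeds $3Y$. Thus every frozen server is a stopping server. Frozen clients are assigned only to frozen servers. Hence every visited client $c\ne c_0$ has $a_c=1$ and $o_c=1+z_c$.

*The walk stops almost surely.* Otherwise it has a recurrent class, with some client set $Q$. All neighbors of $Q$ are full, and the clients assigned to them are exactly those in $Q$. Then $Q$ and its neighbors form a closed set of slack zero, which contradicts (3).

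*An entropy bound.* Let $\nu_v<\infty$ be the expected number of visits to $v$. Then $\nu_{c_0}=1$ and $\nu_s=\sum_cx_{cs}\nu_c/o_c$. Apply Jensen's inequality for $t\ln t$ at each server, using $\sum_cx_{cs}\le u_s$, and sum over the servers. This gives
$$\sum_s\nu_s\ln\frac{\nu_s}{u_s}\le\sum_c\nu_c\ln\frac{\nu_c}{o_c}.$$

A server $s$ that is not stopping has $u_s$ assigned clients, each with $\nu_c=\nu_s/u_s$. Its term on the left equals the sum of $\nu_c\ln\nu_c$ over these clients. The values $\nu_s$ of the stopping servers sum to $1$. Cancelling the equal terms and using concavity of the logarithm yields
$$\sum_{c\ne c_0}\nu_c\ln(1+z_c)\le\ln\frac1{o_{c_0}}+\sum_{s\text{ stopping}}\nu_s\ln\frac{u_s}{\nu_s}\le\ln4+\ln U\le H.\tag{10}$$

*Prices rarely rise much.* A step from a server to a client lowers the price. By (4), a step out of a client $c$ raises $\ln y$ in expectation by at most
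$$\sum_s\frac{x_{cs}}{o_c}\cdot\frac{y_s-y_c}{y_c}\le\frac{3\deg(c)}{o_cy_c}\le\frac6K\cdot\frac{z_c}{o_c}.$$
The ratio $z_c/o_c$ is at most $1$ for $c_0$, and at most $\ln(1+z_c)$ for every other visited client. By (10), the upward steps sum to at most $6(H+1)/K=1/4$ in expectation. By Markov's inequality, the walk reaches a price above $3Y$ with probability less than $1/4$.

*The walk is short.* Every visited client $c\ne c_0$ has $y_c\le3Y$. So $z_c\ge w_0/(6Y)$ by (4), and
$$\ln(1+z_c)\ge\frac1{1+6Y/w_0}.$$
By (10), the expected number of client visits is at most $1+H(1+6Y/w_0)$. This is at most $L/4$, because $Y\le2\bar\ell$. The walk thus exceeds $L$ visits with probability at most $1/4$.

Outside these two bad events, the walk reaches a server that is not full within $L$ visits. ∎

**Proof of Theorem 1.2.** Since $\bar\ell\le2Y$, inequality (9) gives
$$\sum L=O\big(H(n+B\Lambda_{\max}/w_0)\big)=O(n\log^3m).$$
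This bounds the number of replacements for every outcome of the random choices.

By Lemma 6.1, each augmentation takes at most two attempts in expectation, and each step takes $m^{o(1)}$ amortized time. The lemma holds for every $M$ and uses only fresh random bits. The bound therefore holds against an adaptive adversary. ∎

## 7 Putting It All Together

### 7.1 Directed Networks

**Proof of Theorem 1.1.** For an internal vertex $v$, let $\mathrm{in}_v$ be its capacity from the source and $\mathrm{out}_v$ its capacity to the sink. Let $k_{vv'}$ denote the capacities of the internal edges. We build a bipartite instance as follows.

- Each vertex $v$ becomes a server of capacity $1+\mathrm{out}_v+\sum_{v'}k_{vv'}$.
- Each vertex $v$ also gets a client of supply $1+\mathrm{in}_v$, adjacent only to $v$.
- Each internal edge $(v,v')$ becomes a client of supply $k_{vv'}$, adjacent to $v$ and $v'$.

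Among closed sets with server set $X$, the cheapest contains every client whose neighbors all lie in $X$. Its cut value is
$$\sum_v1+\sum_{(v,v')}k_{vv'}+\Big(\sum_{v\notin X}\mathrm{in}_v+\sum_{v\in X}\mathrm{out}_v+\sum_{v\in X,\,v'\notin X}k_{vv'}\Big).$$
The expression in parentheses is the capacity of the corresponding cut in the network. The other terms do not depend on $X$.

A new client of supply $\delta$, adjacent only to $v$, adds $\delta\cdot\mathbf 1[v\notin X]$ to this value. This simulates raising $\mathrm{in}_v$ by $\delta$. Up to the known constant $\delta$, it also simulates lowering $\mathrm{out}_v$ by $\delta$.

A new vertex with outgoing edges becomes a new server followed by new clients, and it changes no old capacity. Theorem 5.1 therefore applies, and $Z\cap S$ is the source side of a minimum cut. ∎

### 7.2 Weighted Assignments

We use Theorem 5.1 as a black box to run the ascending auction of [DGS86].

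**Setup.** Let $\omega_{cs}$ be the edge weights. Give each client $c$ a private dummy server of capacity $b_c+1$, joined to it by an edge of weight $0$. We may then require every client to be fully assigned.

Maintain integer server prices $p_s$, initially $0$, and define
$$\pi_c=\max_s(\omega_{cs}-p_s).$$
An edge is *tight* if it attains this maximum.

**Algorithm.** We run one instance of Theorem 5.1 on *copies* of the vertices. A copy is *live* if it is not frozen. Every server receives a copy when it arrives, and arriving clients enter a queue.

While the queue is nonempty, remove a client and insert a copy of it. Join this copy, along its tight edges, to the live copies of the servers. Whenever a set $R$ is frozen, do the following.

1. Raise the price of every server in $R$ by $1$, and insert a fresh copy of it.
2. Put every client of $R$ into the queue.

**Invariants.** We maintain two properties.

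1. The edges from a live client to live servers are exactly its tight edges.
2. Some flow on tight edges, respecting the supplies of all clients that have arrived, fills every server of positive price.

Suppose that $R$ is frozen, so that the enlarged set $Z$ is a minimum cut of the instance.

Every client that remains live is routed outside $Z$ by a maximum flow. It therefore keeps a tight edge to a server outside $R$, and its value $\pi_c$ is unchanged. Its edges into $R$ stop being tight. This preserves the first invariant.

All tight edges of a client in $R$ lead into $R$, because $Z$ is closed. Its value $\pi_c$ thus drops by exactly $1$, and these edges remain tight. A maximum flow of the instance fills the servers of $R$ from the clients of $R$, since the previously frozen set is closed. Use this flow on the servers of $R$, and keep the old flow on all other servers. The part that we keep uses no client of $R$, and its edges remain tight. This preserves the second invariant.

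**Correctness.** When the queue is empty, every client has a live copy. So some flow on tight edges assigns all clients fully.

Augment the flow of the second invariant to a maximum flow on the tight edges. Augmenting paths never lower the load of a server. The result therefore assigns all clients and fills all servers of positive price. By complementary slackness it is optimal, and its weight is
$$\sum_cb_c\pi_c+\sum_su_sp_s.$$
We maintain this sum as prices rise and clients are inserted.

**Total Update Time.** A dummy server is never frozen. Indeed, when it first became frozen, it would have to be filled by a single copy of its client, whose supply is too small.

Hence $\pi_c\ge0$ always holds. Moreover, every client of $R$ has $\pi_c\ge1$ before the prices rise, since otherwise its dummy server would be in $R$. Each server of $R$ has a tight edge to such a client, so its price is at most $P-1$.

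Every vertex is therefore copied at most $P+1$ times, and the instance has size $O(mP)$. Theorem 5.1 gives total time $(mP)^{1+o(1)}$. This is $m^{1+o(1)}P$, since $P\le m^{O(1)}$.

### 7.3 The Lower Bound

Consider a Boolean $N\times N$ matrix $A$ and $N$ pairs of Boolean vectors $(p^t,q^t)$, which arrive online. Under the OMv conjecture, the Boolean products $(p^t)^\top Aq^t$ cannot be computed in $O(N^{3-\delta})$ total time for any constant $\delta>0$ [HKNS15].

Put $P=2N+2$. Create unit-capacity servers $X_i$, $Y_j$ and $T_{j,t}$ for $i,j,t\in[N]$. Insert the following unit-supply clients.

- Client $x_i$ has edges of weight $P$ to $X_i$ and to every $Y_j$ with $A_{ij}=1$.
- Client $y_j$ has an edge of weight $P$ to $Y_j$, and an edge of weight $P-2t$ to each $T_{j,t}$.

To *block* a server means to insert a client that has a single edge, of weight $P$, to that server. Round $t$ has three steps.

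1. Block every $T_{j,t}$ with $q^t_j=0$.
2. Insert a query client with edges of weight $2t+1$ to all $X_i$ with $p^t_i=1$, and read the optimum.
3. Block the remaining servers $T_{j,t}$.

Consider the matching that assigns each $x_i$ to $X_i$, each $y_j$ to $Y_j$, and each blocker to its server. It has no alternating cycles. An alternating path can gain weight only if it starts at a query client, say from round $t'\le t$.

If such a path leaves a previously matched client unmatched, it loses weight, because $P>2t'+1$. Otherwise it passes through some $X_i$ and $Y_j$ and ends at an unblocked server $T_{j,t''}$, where $t''\ge t$. Its gain is then $2t'+1-2t''$. This is positive exactly when $t'=t''=t$.

So the optimum in step 2 exceeds the known weight of this matching exactly when $(p^t)^\top Aq^t=1$. The instance has $m=O(N^2)$ and $P=O(N)$. Total time $m^{1+o(1)}P^{1-\delta}$ would therefore refute the OMv conjecture. This completes the proof of Theorem 1.3. ∎
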